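\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\floor}[1]{\left\lfloor #1 \right\rfloor}
\newcommand{\hittingset}{{\sc Hitting Set}}

\begin{document}

\title{Guarding Galleries with Holes from the Vertices:\\ A Proof of Shermer's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every polygon with $n$ vertices and $h$ holes can be guarded by $\floor{(n+h)/3}$ of its vertices, and that such guards can be found in polynomial time. The bound is tight and was conjectured by Shermer in 1982. We first extend the problem from triangulations to complexes of convex cells, with a potential that equals $n+h$ on a triangulation. We then show by discharging that a complex can always be simplified, either by placing a guard that the potential pays for, or by cutting or reshaping the complex at no cost. The bound was previously known for one hole, and for guards that need not stand at vertices. The general bound for vertex guards was O'Rourke's $\floor{(n+2h)/3}$.
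\end{abstract}

\section{Introduction}

\subsection{The art gallery problem with holes}

The oldest question about art galleries asks how many guards are needed, in the worst case, for a gallery with a given number of walls. We model the gallery as a closed connected region $P$ bounded by $h+1$ disjoint simple polygonal cycles. One cycle is the outer boundary and the others bound the \emph{holes}. The total number of vertices is $n$. A guard $g$ \emph{sees} a point $q$ if the segment $gq$ lies in $P$, and a set of guards \emph{guards} $P$ if together they see all of it. \emph{Vertex guards} must stand at vertices of $P$, while \emph{point guards} may stand anywhere in $P$. General references are O'Rourke's book \cite{orourke87} and the surveys of Shermer \cite{shermer92} and Urrutia \cite{urrutia00}.

For $h=0$, Chv\'atal \cite{chvatal75} proved that $\floor{n/3}$ vertex guards always suffice and are sometimes necessary. Fisk \cite{fisk78} gave a short proof by 3-colouring a triangulation. Cutting along a diagonal removes a hole and adds two vertices, which gives O'Rourke's bound of $\floor{(n+2h)/3}$ vertex guards. In 1982 Shermer constructed polygons with arbitrarily many holes that require $\floor{(n+h)/3}$ guards, and conjectured that this many vertex guards always suffice. He later proved the case $h=1$. These results are presented in \cite[Chapter~5]{orourke87}.

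For point guards the bound $\floor{(n+h)/3}$ was proved by Hoffmann, Kaufmann and Kriegel \cite{hkk91} and, independently, by Bjorling-Sachs and Souvaine \cite{bss95}. Both proofs use guard positions that are not vertices. To our knowledge, the conjecture for vertex guards has remained open for every $h\ge 2$.

Our contribution is a proof of Shermer's conjecture for all $h$.

\subsection{Vertex guarding as an instance of \hittingset}

\subsubsection{Bounds from the set system}

To guard $P$ from its vertices is to hit, for every point of $P$, the set of vertices that see it. For simple polygons this set system has much structure. Its VC-dimension is bounded \cite{valtr98}, in fact by six \cite{ah26}, and King and Kirkpatrick \cite{kk11} built small $\varepsilon$-nets for it to obtain an $O(\log\log\mathrm{OPT})$-approximation. With holes, the minimization problem is as hard to approximate as {\sc Set Cover} \cite{esw01}.

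One property survives the introduction of holes. Every point lies in a triangle of a triangulation, so it sees at least three vertices. Under uniform weights the guarding sets are therefore exactly the $\varepsilon$-nets for $\varepsilon=3/n$. Chv\'atal's theorem gives a net of size at most $1/\varepsilon$. The following theorem says that each hole adds at most a third of a guard.

\begin{thm}\label{thm:main}
Every polygon with $n$ vertices and $h$ holes can be guarded by at most $\floor{(n+h)/3}$ vertex guards.
\end{thm}
\begin{proof}
Section~\ref{sec:main} derives this from a more general statement, Theorem~\ref{thm:complex}. Sections~\ref{sec:guards} and~\ref{sec:reshape} establish the properties of a minimal counterexample to that statement, and Section~\ref{sec:count} shows that they are contradictory.
\end{proof}

The proof is constructive, as we explain in Section~\ref{sec:algorithm}.

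\begin{cor}\label{cor:alg}
A set of at most $\floor{(n+h)/3}$ vertex guards can be found in polynomial time.
\end{cor}

\subsubsection{From triangles to convex cells}

It is not enough to hit every triangle of a given triangulation, since even for one hole this can take more than $\floor{(n+1)/3}$ vertices. Shermer's proof for one hole overcomes this by finding two adjacent triangles whose union is convex, or three consecutive triangles whose union splits into two convex pieces \cite[Chapter~5]{orourke87}. We use the same two geometric moves. We also use a standard method for hypergraph transversals, which is to delete a vertex and charge it to a linear potential (see, e.g., \cite{cm92}).

With many holes the difficulty is that the moves interfere. A cell that has absorbed part of a neighbour is no longer a Euclidean triangle, and a move that was available there may be lost. We identify two conditions on such cells, (A1) and (A2) below. We show that whenever they hold, some simplification is available that preserves them.

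\section{The Main Induction}\label{sec:main}

\subsection{General position}\label{sec:gp}

We may assume that no three vertices of $P$ are collinear. Otherwise, perturb the vertices to get polygons $P_k$ in general position that converge to $P$. After passing to a subsequence, the same set $G$ of at most $\floor{(n+h)/3}$ vertex labels guards every $P_k$. An interior point $q$ of $P$ lies in $P_k$ for all large $k$, so some $g\in G$ sees $q$ in infinitely many $P_k$. The limit of these segments lies in $P$. Thus $G$ sees the interior of $P$, and since the region it sees is closed, $G$ guards $P$.

\subsection{Cells and complexes}

A \emph{cell} is a convex polygon $F\subseteq P$ together with a set $V(F)$ of at least three vertices of $P$ that lie on its boundary. A \emph{vertex of $F$} always means a member of $V(F)$, although the polygon $F$ may have other extreme points. We write $|F|$ for $|V(F)|$ and call $F$ a \emph{triangle} if $|F|=3$. Every vertex of a cell sees the whole cell. The vertices divide the boundary of $F$ into $|F|$ arcs, called \emph{sides}. A side is \emph{straight} if it is a segment and \emph{bent} otherwise.

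A \emph{complex} is a finite set of cells with disjoint interiors, together with a set of \emph{doors}. Each door is a segment that is a side of two cells. The other sides are \emph{walls}. By convexity and general position, two cells share at most one door. The \emph{dual graph} has the cells as nodes and the doors as edges. A door is a \emph{bridge} if it lies on no cycle of this graph. An \emph{ear} is a triangle with exactly one door, and a vertex \emph{has} this ear if it is an endpoint of that door.

A \emph{subcomplex} is obtained by deleting cells; doors leading to deleted cells become walls. We write $K-v$ for the result of deleting from $K$ all cells with vertex $v$. A \emph{chord} of a cell joins two non-consecutive vertices of it. \emph{Splitting} along a chord replaces the cell by two cells with the chord as a door. A \emph{refinement} is the result of zero or more splits. Undoing a split contracts an edge of the dual graph, so a split does not change which of the old doors are bridges.

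\subsection{Corners and angles}

The cells with vertex $v$ have total angle less than $2\pi$ at $v$, since $v$ is a vertex of $P$. The doors ending at $v$ therefore join these cells into paths and never into a cycle. We call each maximal path a \emph{corner} at $v$. A vertex may have several corners. A corner is \emph{convex} if its total angle is at most $\pi$.

A door $uv$ is \emph{blocked at $v$} if the angles of its two cells at $v$ sum to more than $\pi$. If it is blocked at neither end, the union of the two cells is convex.

Suppose that $F$ has angle $\varphi$ at $v$, and that the cells before and after $F$ in its corner have total angles $\alpha$ and $\beta$. We say that $F$ is \emph{central at $v$} if $\alpha+\varphi>\pi$ and $\varphi+\beta>\pi$.

\begin{lemma}\label{lem:angles}
The following hold within any corner at a vertex $v$.
\begin{enumerate}
\item[(a)] If $F$ is central at $v$, then no other cell is, and every door blocked at $v$ is a side of $F$.
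\item[(b)] At most two doors are blocked at $v$. If two are, they are sides of a cell that is central at $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
A corner cannot contain two disjoint sets of cells that each have total angle more than $\pi$. This gives (a). It also shows that two doors blocked at $v$ belong to a common cell. That cell is central, and (a) excludes a third door.
\end{proof}

A complex is \emph{admissible} if it satisfies two conditions.
\begin{enumerate}
\item[(A1)] Every bent wall has an endpoint at which its cell lies in a convex corner.
\item[(A2)] A triangle that lies on a cycle of the dual graph and has a bent wall is not central at the vertex opposite that wall.
\end{enumerate}
Deleting cells only shrinks corners, destroys cycles and creates straight walls. Hence every subcomplex of an admissible complex is admissible. A split preserves (A1), and it can violate (A2) only at one of the two new cells.

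\subsection{The potential}

The \emph{components} of a complex are the classes of cells connected by chains in which consecutive cells have a common vertex. A component may consist of several connected parts of the dual graph. If $K$ has $D(K)$ doors and $C(K)$ components, its \emph{potential} and \emph{size} are
\[
\Phi(K)=\sum_{F\in K}\bigl(|F|-1\bigr)-D(K)+C(K),
\qquad
t(K)=\sum_{F\in K}\bigl(|F|-2\bigr).
\]
Neither is changed by a split.

A \emph{cover} of $K$ is a set of vertices of $P$ that sees every point of every cell, and contains a vertex of every cell that has at most one door. Adding $v$ to a cover of $K-v$ gives a cover of $K$.

\begin{thm}\label{thm:complex}
Every admissible complex $K$ has a cover with at most $\Phi(K)/3$ vertices.
\end{thm}

A triangulation of $P$, with its diagonals as doors, is admissible because it has no bent walls. It has $n+2h-2$ triangles and $n+3h-3$ doors, so its potential is
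\[
2(n+2h-2)-(n+3h-3)+1=n+h.
\]
Thus Theorem~\ref{thm:complex} implies Theorem~\ref{thm:main}.

From now on $K$ is a counterexample to Theorem~\ref{thm:complex}. We choose it with minimum size, then with as many bridges as possible, and then with as few cells as possible. The empty complex has potential $0$ and an empty cover, so $K$ is not empty.

\section{Placing guards}\label{sec:guards}

In this section we work out how far the potential drops when a guard is placed, and deduce the basic structure of $K$. The minimality of $K$ will often be used in the form
\begin{equation}\label{eq:nogain}
\Phi(K-v)>\Phi(K)-3\qquad\text{for every vertex $v$ of $K$.}
\end{equation}

\subsection{Deleting a vertex}

\begin{lemma}\label{lem:guard}
Let $H$ be any complex with one component, and let $v$ be a vertex of $H$.
\begin{enumerate}
\item[(a)] $\Phi(H-v)\le\Phi(H)-1$.
\item[(b)] Suppose the dual graph of $H$ is connected. If $v$ has two ears, or if it has an ear and at least two corners, then $\Phi(H-v)\le\Phi(H)-3$.
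\end{enumerate}
\end{lemma}
\begin{proof}
In each corner at $v$, the sides that do not end at $v$ form a path, which we call the \emph{link} of the corner. Suppose that $v$ has $k$ cells in $f$ corners, and that the links contain $u$ walls and $\delta$ doors in total. The cell behind a door of a link lies on the far side of that door's line, so it is not deleted.

The deleted cells contribute $k+u+\delta$ to $\sum(|F|-1)$. With them we lose $k-f$ doors ending at $v$ and $\delta$ other doors. Hence
\[
\Phi(H)-\Phi(H-v)=1+f+u-C(H-v).
\]
Removing the $u$ walls breaks the links into $f+u$ \emph{runs}, each of which is a path of doors or a single vertex. The cells behind consecutive doors of a run share a vertex, so each run meets at most one component of $H-v$. Every component of $H-v$ meets a run, since $H$ has one component. This proves (a).

If the dual graph is connected, every component of $H-v$ contains a cell behind a door of some run. Runs without doors can then be left out of the count. An ear with door $vw$ and third vertex $z$ gives such a run, consisting of $z$ alone. Finally, suppose $f\ge 2$, and take a shortest path in the dual graph between two different corners at $v$. Its inner cells lie in one component of $H-v$, and this component is behind doors of two different runs. So if $v$ has $e$ ears, then $C(H-v)\le f+u-e-\min(1,f-1)$, which proves (b).
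\end{proof}

\subsection{Cutting the complex}

\begin{lemma}\label{lem:cut}
The dual graph of $K$ is connected, and one of the two parts separated by any bridge is a single triangle.
\end{lemma}
\begin{proof}
Potentials add over components, so $K$ has one component. Suppose that we partition $K$ into nonempty subcomplexes $K_1$ and $K_2$, each with one component, and put $\Phi_i=\Phi(K_i)$. By minimality, $K_i$ has a cover with at most $\floor{\Phi_i/3}$ vertices. If $3\mid\Phi_i$ and $w$ is any vertex of $K_i$, then Lemma~\ref{lem:guard}(a) shows that $K_i-w$ has a cover with at most $\Phi_i/3-1$ vertices.

If the dual graph is disconnected, there is such a partition with no door between $K_1$ and $K_2$. They share a vertex $w$, and $\Phi(K)=\Phi_1+\Phi_2-1$. If some $\Phi_i$ is not divisible by $3$, the union of the covers of $K_1$ and $K_2$ has at most $\Phi(K)/3$ vertices. Otherwise we take $w$ and covers of $K_1-w$ and $K_2-w$, which is at most $(\Phi_1+\Phi_2)/3-1$ vertices. In both cases $K$ is not a counterexample.

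Now suppose that a bridge $cd$ separates $K_1$ from $K_2$, and that both have size at least $2$. Then $\Phi(K)=\Phi_1+\Phi_2-2$. Let $r_i\in\{0,1,2\}$ be the residue of $\Phi_i$ modulo $3$. If $r_1+r_2\ge2$, we take the union of the two covers. If $r_1=r_2=0$, we take $c$ and covers of $K_1-c$ and $K_2-c$.

By symmetry, the remaining case is $r_1=0$ and $r_2=1$. Let $z$ be a third vertex of the cell of $K_1$ that has the door $cd$. Attach the Euclidean triangle $cdz$ to $K_2$ as an ear. The resulting complex is admissible, is smaller than $K$, and has potential $\Phi_2+1$. It therefore has a cover with at most $(\Phi_2-1)/3$ vertices, and by definition this cover contains some $w\in\{c,d,z\}$. Since $w$ is a vertex of $K_1$, we can add a cover of $K_1-w$ with at most $\Phi_1/3-1$ vertices. This covers $K$ with at most $\Phi(K)/3$ vertices, a contradiction.
\end{proof}

\subsection{The core}

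We call the cells of $K$ that are not ears \emph{core cells}, and the doors that are not bridges \emph{core doors}.

\begin{lemma}\label{lem:core}
The complex $K$ has the following properties.
\begin{enumerate}
\item[(a)] No chord becomes a bridge in a refinement of $K$.
\item[(b)] There is at least one core cell, and every core cell lies on a cycle of the dual graph. The bridges are exactly the doors of the ears.
\item[(c)] Every core door is blocked at one or both of its ends.
\item[(d)] In a core cell, both sides adjacent to a wall are core doors.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) A chord that is a bridge in some refinement is a bridge when it alone is split. That split preserves (A2), since a triangle with a wall and a bridge lies on no cycle. If the split cell had at most one door, so does one of its two parts. Hence every cover of the new complex covers $K$, and we have a counterexample of the same size with more bridges.

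(b) By (a), a cell with at most one door has no chord, so it is a triangle. Suppose the dual graph has no cycle. Then all cells are triangles by (a), and Lemma~\ref{lem:cut} shows that $K$ is one triangle with at most three others attached to it. So $\Phi(K)=t(K)+2$. If $t(K)\le3$, one vertex belongs to all the cells. If $t(K)=4$, two vertices of the middle triangle form a cover. Thus there is a cycle, and the rest follows from Lemma~\ref{lem:cut}.

(c) If a core door is blocked at neither end, we merge its two cells into one convex cell. The new cell has at least four vertices, so the complex remains admissible. The size, potential, bridges and ears are unchanged. We obtain a counterexample with fewer cells.

(d) Suppose that neither side of a core cell at its vertex $v$ is a core door. The cell has at least two core doors by (b), so it is not a triangle. The chord that cuts off $v$ then contradicts (a).
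\end{proof}

By Lemma~\ref{lem:core}(a), refinements of $K$ have the same bridges and ears as $K$. We use the terms core cell and core door for them as well.

\begin{lemma}\label{lem:trim}
Let $T$ be a core triangle with a wall in a refinement of $K$. Deleting $T$ leaves the dual graph connected and the potential unchanged. The same holds for deleting both $T$ and $J$, where $J$ is a triangle with three core doors, one of which it shares with $T$.
\end{lemma}
\begin{proof}
The two doors of $T$ are not bridges, so the dual graph stays connected without $T$. Exactly three doors lead from $T$ and $J$ to other cells. If those cells formed several connected parts, one part would be attached by a single door, which would be a bridge. Each of the two deletions lowers both $\sum(|F|-1)$ and the number of doors by $2$.
\end{proof}

\begin{lemma}\label{lem:forbidden}
The complex $K$ has the following properties.
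\begin{enumerate}
\item[(a)] No vertex has two ears.
\item[(b)] If $v$ has an ear, then every wall of a core cell with vertex $v$ ends at $v$.
\item[(c)] No link contains three consecutive sides of core cells that are, in order, a wall, a core door and a wall.
\end{enumerate}
\end{lemma}
\begin{proof}
In each case we contradict (\ref{eq:nogain}) using Lemma~\ref{lem:guard}(b). For (a) this is immediate. For the other parts, let $v$ be the vertex in question, and split all its cells along the chords from $v$. This does not change $K-v$.

For (b), a wall that does not end at $v$ lies in a core triangle $T$ with vertex $v$. Delete $T$. By Lemma~\ref{lem:trim} the dual graph is still connected and the potential is still $\Phi(K)$. Now $v$ has an ear and at least two corners.

For (c), let $T$, $J$ and $N$ be the triangles that join $v$ to the three sides. Delete $T$ and $J$, again using Lemma~\ref{lem:trim}. Now $v$ has the ear $N$ and at least two corners.
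\end{proof}

\section{Reshaping cells}\label{sec:reshape}

The reductions so far have placed guards. We now describe two operations that place none. Each lowers the size by one, while keeping the potential, the union of the cells, and all existing ears. Any cover of the result is then a cover of $K$, so the result cannot be admissible.

\subsection{Dropping a vertex}

\begin{lemma}\label{lem:drop}
Let $F$ be a core cell of $K$.
\begin{enumerate}
\item[(a)] No door of $F$ is adjacent to two walls of $F$.
\item[(b)] If $|F|\ge5$, all walls of $F$ are straight.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $|F|\ge4$ and that $F$ has consecutive vertices $c,d,a$, where $cd$ is a wall. Then $da$ is a core door. We \emph{drop} $d$ by removing $da$ from the set of doors and $d$ from $V(F)$, leaving the polygon $F$ as it is. The dual graph stays connected, so the potential is unchanged. The only new bent wall is the side of $F$ from $c$ to $a$. Corners only shrink, so the result is admissible provided that this wall satisfies (A1) and that $F$ satisfies (A2).

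If (a) fails, then $|F|\ge4$ by Lemma~\ref{lem:core}(d), and we may assume that the other side of $F$ at $a$ is also a wall. After the drop, $F$ alone forms a corner at $a$, and this corner is convex. If $F$ has become a triangle, it has two walls and lies on no cycle. The result is admissible, a contradiction.

If (b) fails, (A1) lets us name a bent wall $cd$ so that the corner of $F$ at $c$ is convex. After we drop $d$, that corner is still convex and $F$ has at least four vertices. Again the result is admissible.
\end{proof}

\subsection{Absorbing a triangle}

Let $T$ be a core triangle, in a refinement of $K$, with wall $cd$ and third vertex $a$. The cells behind its doors $ac$ and $ad$ are its \emph{flanks}. We call $T$ \emph{absorbable} if $ac$ is not blocked at $c$ and $ad$ is not blocked at $d$. A flank is \emph{exceptional} if it is a triangle with three core doors and is central at the vertex that it does not share with $T$. That vertex is its \emph{apex}.

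\begin{lemma}\label{lem:absorb}
Let $T$ be an absorbable triangle in an admissible refinement of $K$, with vertices named as above.
\begin{enumerate}
\item[(a)] At least one flank of $T$ is exceptional.
\item[(b)] Suppose that exactly one flank $J$ is exceptional, and let $y$ be its apex. Then $y$ has no ear, and the cell behind the door $ya$ of $J$ has no wall ending at $a$.
\end{enumerate}
\end{lemma}
\begin{proof}
We distribute $T$ among its flanks. Take the line through one of the two edges of $P$ at $a$. It divides the angle of $P$ at $a$ into at most two wedges, each of angle at most $\pi$.

If the line passes through the interior of $T$, we cut $T$ along it and give each flank the part adjacent to it. Otherwise $T$ lies in one wedge, and so do all the cells of its corner on at least one side of $T$. We then give all of $T$ to the flank on such a side. In both cases we delete the cell $T$ and its two doors, and leave the vertex sets of the flanks unchanged. Call the result $K'$.

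Consider a flank that has grown, say the one behind $ac$. Its angle at $c$ is at most $\pi$, because $ac$ was not blocked at $c$. Its entire new corner at $a$ lies in one wedge. Hence the enlarged flank is convex, and its new bent wall from $a$ to $c$ satisfies (A1). A flank that has not grown receives a straight wall. The dual graph of $K'$ is the one obtained by deleting $T$, so Lemma~\ref{lem:trim} gives $\Phi(K')=\Phi(K)$.

No corner has grown, so (A1) continues to hold for the old walls. If both sides of a cell at some vertex are still doors, then its angle there is unchanged and the total angles before and after it have not increased. So it has not become central there. It follows that (A2) can fail in $K'$ only at a flank that is a triangle, still lies on a cycle, and is central opposite its new wall. Such a flank is exceptional. Since $K'$ cannot be admissible, this proves (a).

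For (b), the only possible violation of admissibility in $K'$ is at $J$. Thus $K'-y$ is admissible, and adding $y$ to any cover of it gives a cover of $K$. By minimality,
\[
\Phi(K'-y)>\Phi(K)-3 .
\]
Now delete $J$ from $K'$. By Lemma~\ref{lem:trim} the dual graph stays connected and the potential stays $\Phi(K)$. The vertex $y$ now has at least two corners, so by Lemma~\ref{lem:guard}(b) it has no ear, either in this complex or in any refinement of it. In particular $y$ has no ear in $K$. If the cell behind $ya$ had a wall $ap$, then its part with vertices $y,a,p$ would now be an ear with door $yp$, after a split along $yp$ if necessary. So there is no such wall.
\end{proof}

\section{Discharging}\label{sec:count}

\subsection{Moving the tokens}

A \emph{core corner} is a corner of $K$ that contains a core cell. Its core cells are consecutive, and at each of their two ends there is either a wall or the door of an ear. We give each core corner one \emph{token} for each such wall. By Lemma~\ref{lem:forbidden}(a), a core corner starts with one token if it contains an ear, and with two tokens otherwise.

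Consider the token given for the end $d$ of a wall $cd$ of a core cell $F$. Let $da$ be the other side of $F$ at $d$. It is a core door, and we say that $F$ \emph{puts} this token \emph{on} $da$. The token moves by the following rule.
\begin{quote}
If $da$ is blocked at $d$, the token stays where it is. Otherwise it moves to the corner of $F$ at $a$.
\end{quote}
We say that a corner \emph{holds} the tokens it has after these moves. By Lemma~\ref{lem:core}(c), a corner only holds tokens on doors that are blocked at that corner. By Lemma~\ref{lem:drop}(a), each cell puts at most one token on each of its doors.

\begin{lemma}\label{lem:quad}
In a core cell with four vertices, there is no token on the side opposite a wall.
\end{lemma}
\begin{proof}
Let the cell have vertices $c,d,a,x$ in this order, with wall $cd$, and suppose that $ax$ is a core door. The sides $da$ and $xc$ are core doors, so the cell itself puts no token on $ax$. If the cell behind $ax$ does, then by symmetry it has a wall $xp$. The sides $dc$, $cx$ and $xp$ are then consecutive in a link of $a$, contradicting Lemma~\ref{lem:forbidden}(c).
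\end{proof}

A token moves to $a$ only from a wall that does not end at $a$. By Lemma~\ref{lem:forbidden}(b), a corner that contains an ear therefore holds at most its own token. So a corner holds more tokens than it started with only if it holds at least three. We call such a corner \emph{overloaded}.

\subsection{Overloaded corners}

\begin{lemma}\label{lem:overload}
Every overloaded corner holds exactly three tokens. Moreover, the overloaded corners can be assigned distinct \emph{partners}, where a partner is a non-convex core corner that contains no ear and holds at most one token.
\end{lemma}
\begin{proof}
We refer to a corner by its vertex when the cells under discussion determine it.

Let $a$ be overloaded. A door has at most two tokens on it, so by Lemma~\ref{lem:angles}(b) exactly two doors are blocked at $a$, and they are sides of a core cell $F$ that is central at $a$. The two cells behind these doors contribute at most one token each, so $a$ holds a token put there by $F$. Since $F$ has no wall at $a$, this token has moved. Hence $F$ has consecutive vertices $c,d,a$ such that $cd$ is a wall and $da$ is not blocked at $d$. There are four cases.

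\begin{enumerate}
\item \emph{$|F|=4$.} The other door of $F$ at $a$ is opposite the wall $cd$, so it has no token by Lemma~\ref{lem:quad}. Then $a$ is not overloaded, and this case does not occur.

\item \emph{$|F|\ge5$.} Split $F$ along $ac$, and let $T$ be the part with wall $cd$. All walls of $F$ are straight by Lemma~\ref{lem:drop}(b), so this refinement is admissible. The triangle $T$ is absorbable, because $F$ is convex at $c$. Its flank inside $F$ has at least four vertices, so by Lemma~\ref{lem:absorb}(a) the flank behind $ad$ is exceptional. An exceptional flank has no wall and contributes no token. Thus $a$ holds exactly three tokens.

\item \emph{$|F|=3$ and $ac$ is not blocked at $c$.} Now $T=F$ is absorbable, so it has an exceptional flank. Again $a$ holds exactly three tokens. One of them comes from the other flank, which is therefore not exceptional.

\item \emph{$|F|=3$ and $ac$ is blocked at $c$.} The token that $F$ puts on $ac$ stays at $c$. So $a$ holds exactly three tokens, one from $F$ and one from each flank of $F$.
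\end{enumerate}

\emph{The partner in cases 2 and 3.} Exactly one flank $J$ of $T$ is exceptional, and it is a cell of $K$. Let $y$ be its apex, and let $ab$ be the door it shares with $F$, where $b\in\{c,d\}$. We take the corner of $J$ at $y$ as the partner. It is not convex, since $J$ is central there, and it contains no ear by Lemma~\ref{lem:absorb}(b).

By Lemma~\ref{lem:angles}(a), this corner can only hold tokens on $ya$ and $yb$, and $J$ itself puts none there. The cell behind $ya$ has no wall ending at $a$, by Lemma~\ref{lem:absorb}(b). It has no wall $yp$ either, because $cd$, $by$ and $yp$ would then be consecutive in a link of $a$, contradicting Lemma~\ref{lem:forbidden}(c). So there is no token on $ya$ and at most one on $yb$.

The partner determines $a$. Indeed, $J$ is the only central cell of the partner, and the side of $J$ opposite $y$ is blocked at $a$ but not at $b$.

\emph{The partner in case 4.} Let $G$ be the flank behind $ac$. This door is blocked at both ends, so the token that $G$ puts on it has not moved. Hence $G$ has a wall $ap$. We take the corner of $F$ and $G$ at $c$ as the partner. It is not convex, and the wall $ap$ shows, by Lemma~\ref{lem:forbidden}(b), that it contains no ear. It holds one token on $ac$, and we claim that it holds no other.

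Suppose that it does. Since $F$ has a wall at $c$, Lemma~\ref{lem:angles}(b) shows that this token is on the other side $cq$ of $G$ at $c$, and that $G$ is central at $c$. We have $|G|\ne4$ by Lemma~\ref{lem:quad}, as $cq$ would be opposite the wall $ap$.

The wall $cd$ is straight by (A2), since $F$ is central at $a$. The wall $ap$ is also straight, by (A2) if $|G|=3$ and by Lemma~\ref{lem:drop}(b) if $|G|\ge5$. Thus $F$ is the Euclidean triangle $acd$, and the Euclidean triangle $acp$ has the same angle at $a$ as $G$. The angles of these two triangles at $a$ sum to more than $\pi$. Their angles at $c$ therefore sum to less than $\pi$.

If $|G|=3$, this contradicts the assumption that $ac$ is blocked at $c$. If $|G|\ge5$, split $G$ along $cp$. This refinement is admissible by Lemma~\ref{lem:drop}(b), and $F$ is absorbable in it. One flank of $F$ has the wall $ap$. The other flank also has a wall, since it contributes a token. So neither is exceptional, which contradicts Lemma~\ref{lem:absorb}(a) and proves the claim.

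Here too the partner determines $a$, as the far end of the door on which its only token lies.

Finally, no corner is a partner of both kinds. At a partner of the first kind, every blocked door belongs to a cell without walls, by Lemma~\ref{lem:angles}(a). At a partner of the second kind, the blocked door $ac$ lies between two cells that both have walls.
\end{proof}

We can now finish the proof.

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
Let every overloaded corner pass one token to its partner. By Lemma~\ref{lem:overload}, no corner now has more tokens than it started with. It remains to find a corner that has fewer.

There is a core corner whose core cells have total angle at most $\pi$. If some core cell has a bent wall, (A1) provides one. Otherwise every core cell is the convex hull of its vertices, and we take a core corner at an extreme point of the convex hull of all the core cells.

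No core door is blocked at this corner, so it held no token. It is not a partner, because a partner consists entirely of core cells and is not convex. It therefore ends with no token, although it started with at least one. This is impossible, since tokens have only been moved. Hence the counterexample $K$ does not exist.
\end{proof}

\subsection{The algorithm}\label{sec:algorithm}

\begin{proof}[Proof of Corollary~\ref{cor:alg}]
We start from a triangulation and follow the proof recursively. Given an admissible complex of size $t$, we cut it in two if one of the reductions of Lemma~\ref{lem:cut} applies. Otherwise we perform the splits and merges of Lemma~\ref{lem:core}, testing again for a cut after each one. Each split adds a bridge, and each merge removes a cell without removing a bridge, so there are $O(t)$ of them. The small cases of Lemma~\ref{lem:core}(b) are solved directly.

In every other case, the token count shows that one of the reductions in the proofs of Lemmas~\ref{lem:forbidden}, \ref{lem:drop} and~\ref{lem:absorb} applies. Lemma~\ref{lem:absorb} was used after at most one split, so there are polynomially many candidates to try. Each reduction leaves a single admissible complex of smaller size. A cut leaves two complexes of sizes at most $t_1$ and $t_2$, where $t_1+t_2=t$, or of sizes at most $t_1$ and $t_2+1$, where in addition $t_1,t_2\ge2$. By induction there are at most $t^2$ calls on nonempty complexes.

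The algorithm needs to store only the combinatorial structure, which walls are bent, and the two boundary directions of each cell at each of its vertices. Under all our operations these directions run along lines through two vertices of $P$. Every geometric test is therefore an orientation test on the input vertices. If $P$ is not in general position, we answer these tests for a symbolic perturbation \cite{em90}. The output then guards $P$ by the limiting argument of Section~\ref{sec:gp}.
\end{proof}

\section{Open problems}

\begin{itemize}
\item Fisk's argument produces three guarding sets whose sizes sum to $n$. Does every polygon with holes have three vertex guarding sets whose sizes sum to at most $n+h$? Our proof does not show this, because Lemma~\ref{lem:cut} relies on rounding.

\item What is the worst-case number of vertex guards when $n$ is close to $3h$, so that almost all holes are triangles?

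\item We have made no attempt to optimize the running time. Can $\floor{(n+h)/3}$ vertex guards be found in $O(n\log n)$ time?
\end{itemize}

\end{document}
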